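\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\title{Digraph Ramsey numbers: short cycles versus acyclic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $g\ge 3$, let $r_g(t)$ be the least $n$ such that every $n$-vertex digraph has a directed cycle of length at most $g$ or an acyclic set of size $t$. For fixed $g$ and large $t$ we prove that
$$t^{\,a(\log t/\log\log t)^{1/(g-1)}}<r_g(t)<t^{\,3(\log t)^{1/k}},$$
where $a=a(g)>0$ and $k=\lfloor (g-1)/2\rfloor$. In particular, there are oriented graphs with no directed triangle in which every acyclic set has size $n^{o(1)}$. This disproves a conjecture of Harutyunyan and McDiarmid. The lower bound comes from a random construction and a supersaturation theorem for blowups, which together also prove a conjecture of He and Nie on Erd\H os--Rogers functions of hypergraphs. The upper bound comes from growing balls.
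\end{abstract}

\section{Introduction}
A digraph $D$ with vertex set $V(D)$ is a set of ordered pairs of distinct vertices, called edges. It is an oriented graph if it has no directed cycle of length two. Write $\vec C_s$ for the directed cycle of length $s$. A set of vertices is acyclic if it spans no directed cycle, and the dichromatic number of $D$ is the least number of acyclic sets that cover $V(D)$. We say that $D$ is $H$-free if it has no subgraph isomorphic to $H$. For $g\ge3$, the Ramsey number $r_g(t)$ is the minimum $n$ such that every digraph on $n$ vertices contains a directed cycle of length at most $g$ or an acyclic set of size $t$. All logarithms are to base 2.

The size of acyclic sets in $H$-free tournaments is a central question in Ramsey theory. Alon, Pach and Solymosi~\cite{APS} showed that the Erd\H os--Hajnal conjecture~\cite{EH} is equivalent to the following statement: for every tournament $H$ there is $\epsilon>0$ such that every $H$-free tournament on $n$ vertices has an acyclic set of size $n^{\epsilon}$. Harutyunyan and McDiarmid conjectured that the same holds for all $H$-free \emph{oriented graphs} (see~\cite{HLNT}). The first case $H=\vec C_3$ is trivial for tournaments but has remained open for oriented graphs. It asks whether
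\begin{equation}\label{hm} r_3(t)=t^{O(1)}.\end{equation}
The method of Erd\H os and Hajnal gives only $r_3(t)=t^{O(\log t)}$. Harutyunyan, Le, Newman and Thomass\'e~\cite{HLNT} proved that the dichromatic number of a $\vec C_3$-free oriented graph is bounded by a function of its independence number. They conjectured that this function is polynomial, which would imply (\ref{hm}).

There is a parallel question for $r$-uniform hypergraphs ($r$-graphs). Here supersaturation gives polynomial Ramsey numbers, versus cliques, for all iterated blowups of an edge. Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete and Yu~\cite{CFG} conjectured that for $r=3$ the subgraphs of these blowups are the only examples, and Gishboliner, Hajebi and Li~\cite{GHL} recently proved this. He and Nie~\cite{HN} conjectured that the same is true for every $r$ with the edge replaced by an arbitrary $r$-graph $F$.

In this note we show that (\ref{hm}) is false, and that it remains false when all directed cycles up to any fixed length are forbidden.

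\begin{theorem}\label{main}
Fix $g\ge3$ and put $k=\lfloor (g-1)/2\rfloor$. There is a positive constant $a$ such that, for all large $t$,
$$t^{\,a(\log t/\log\log t)^{1/(g-1)}}<r_g(t)<t^{\,3(\log t)^{1/k}}.$$
\end{theorem}

Thus there are $\vec C_3$-free oriented graphs on $n$ vertices whose acyclic sets all have size at most $\exp(O((\log n)^{2/3}(\log\log n)^{1/3}))$. This settles both conjectures on digraphs.

\begin{corollary}\label{cor}
Let $H$ be an oriented graph. There is $\epsilon>0$ such that every $H$-free oriented graph on $n$ vertices has an acyclic set of size $n^\epsilon$ if and only if $H$ is acyclic. Moreover, the dichromatic number of $\vec C_3$-free oriented graphs is not bounded by any polynomial in the independence number.
\end{corollary}

The lower bound is a case of a general result. By a \emph{structure} we mean a digraph or an $r$-graph, and all structures in one statement are of the same kind. An edge of an $r$-graph is regarded as an $r$-tuple of distinct vertices up to reordering. The \emph{lexicographic power} $F^{[\ell]}$ has vertex set $V(F)^\ell$. A tuple of its vertices is an edge if, in the first coordinate where they are not all equal, they form an edge of $F$. Call $G$ \emph{$F$-iterated} if it is a subgraph of $F^{[\ell]}$ for some $\ell$. These are exactly the subgraphs of the $F$-iterated blowups of~\cite{HN}. Let $r(G,F;t)$ be the minimum $n$ such that every structure on $n$ vertices contains $G$ or has an $F$-free set of $t$ vertices. This is the inverse of the generalized Erd\H os--Rogers function, and for $r$-graphs the next theorem is the conjecture of He and Nie.

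\begin{theorem}\label{general}
Fix structures $F$ and $G$, where $F$ has at least one edge. If $G$ is $F$-iterated, then $r(G,F;t)=t^{O(1)}$. If not, and $G$ has $h$ edges, then there is a positive constant $a$ such that, for all large $t$,
$$r(G,F;t)>t^{\,a(\log t/\log\log t)^{1/(h-1)}}.$$
\end{theorem}

The first part of Theorem~\ref{general} follows from the supersaturation principle that Mubayi and R\"odl~\cite{MR} used for tight cycles: a structure that appears in every large set can be blown up at polynomial cost. The principle makes $F$-iterated structures unavoidable. For the second part we give a construction whose small subgraphs are all $F$-iterated. To show that its large sets contain $F$, we prove a blowup theorem for tensor powers in which the exponent does not depend on the number of factors (Theorem~\ref{blowup}).

The way we combine these tensor powers is taken from Gishboliner, Hajebi and Li~\cite{GHL}. The product $\Omega$ below, the use of containers and Shearer's inequality, and the final sampling are theirs. They treat the case where $F$ is a single triple, and find blowups with the arithmetic triangle removal lemma of Fox and Lov\'asz~\cite{FL}. The new step here is Theorem~\ref{blowup}, which uses expansion instead and applies to every $F$. The paper~\cite{GHL} also announces forthcoming work of Hajebi on a more general form of its method, which we have not seen.

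\section{Lower bound construction}
Let $F$ be a structure with vertex set $[f]$ and at least one edge. Both lower bounds follow from the next result.

\begin{theorem}\label{construction}
Let $h\ge2$, $K\ge1$ and $t$ be integers with
\begin{equation}\label{large}\log t\ge 60h^2(330hK)^{h-1}\log(330fhK).\end{equation}
There is a structure $D$ on $t^K$ vertices such that every subgraph of $D$ with at most $h$ edges is $F$-iterated, and every set of $t$ vertices contains a copy of $F$.
\end{theorem}

For fixed $f$ and $h$, condition (\ref{large}) holds with $K=\lceil a(\log t/\log\log t)^{1/(h-1)}\rceil$ when $a$ is small and $t$ is large. A structure with at most one edge is $F$-iterated, so this gives the lower bound in Theorem~\ref{general}.

For Theorem~\ref{main} take $F=\vec C_{g+1}$ and $h=g$. Consider a directed cycle in $F^{[\ell]}$ and the first coordinate in which its vertices are not all equal. In this coordinate each edge of the cycle stays in place or moves one step around $F$, and some edge moves. The number of edges that move is therefore a positive multiple of $g+1$. Hence $D$ has no directed cycle of length at most $g$, and no acyclic set of size $t$.

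Corollary~\ref{cor} follows as well. If $H$ contains $\vec C_g$, then $D$ is an $H$-free oriented graph, and $K$ is arbitrary. If $H$ is acyclic, then an $H$-free oriented graph contains no tournament on $2^{|V(H)|}$ vertices, so by the Erd\H os--Szekeres bound it has an independent set of polynomial size. Finally, $D$ has independence number less than $t$ and dichromatic number more than $t^{K-1}$.

\bigskip

{\bf Proof of Theorem \ref{construction}.} Put
$$m=60h^2K,\qquad s={m-1\choose h-1},\qquad w=\lfloor t^{1/(30hs)}\rfloor,\qquad q=w^{10h},\qquad \ell=s+1.$$
We have $m-1\le s\le(330hK)^{h-1}$, so (\ref{large}) gives the first of the following inequalities. The other two hold because $w^{30hs}\le t\le w^{60hs}$.
\begin{equation}\label{par} w\ge(10fhs)^2,\qquad t\ge q^{3s},\qquad t^K\le w^{sm/h}.\end{equation}

We begin with a system of $q$ points and $q$ lines that has large girth and expands well. Write $\|\cdot\|$ for the operator norm and $J$ for the $q\times q$ matrix with all entries $1/q$.

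\medskip

{\bf Claim 1.} There are sets $W_u(y)\subseteq[q]$, for $u\in[f]$ and $y\in[q]$, with the following properties.
\begin{enumerate}[(i)]
\item For each line $y$, the sets $W_1(y),\ldots,W_f(y)$ are pairwise disjoint. Let $W(y)$ be their union.
\item The bipartite graph joining each line $y$ to the points of $W(y)$ has no cycle of length at most $2h$.
\item Let $T_u$ be the $q\times q$ matrix whose $(y,x)$ entry is $w^{-3}$ if $x\in W_u(y)$ and $0$ otherwise. Then $\|T_u-J\|\le 2/w$ for each $u$.
\end{enumerate}

{\bf Proof of Claim.} Independently for each pair $(y,x)$, place $x$ in at most one of the sets $W_u(y)$, choosing each with probability $w^3/q$. We use the matrix Bernstein inequality~\cite[Theorem 1.6]{T}. It states that if $Z_j$ are independent real $q\times q$ matrices with mean zero and $\|Z_j\|\le1$, and both $\sum_j\mathbb E Z_jZ_j^{T}$ and $\sum_j\mathbb E Z_j^{T}Z_j$ have norm at most $\sigma^2$, then
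$$\mathbb P\Big(\Big\|\sum_jZ_j\Big\|\ge z\Big)\le 2q\exp\Big(-\frac{z^2/2}{\sigma^2+z/3}\Big).$$
Apply this to $w^3(T_u-J)$, with one matrix $Z_j$ for each entry, $\sigma^2=w^3$ and $z=w^2$. The probability that $\|T_u-J\|\ge1/w$ for some $u$ is at most $2fqe^{-w/3}$, which is less than $1/2$ since $w\ge(10fh)^2$.

The expected number of cycles of length at most $2h$ in the graph of (ii) is at most $\sum_{j=2}^h(fw^3)^{2j}\le2w^{8h}$. So we may fix an outcome with at most $4w^{8h}$ such cycles and with $\|T_u-J\|\le1/w$ for all $u$. Choose one line from each of these cycles and make all of its sets empty. Now (i) and (ii) hold. If $\Pi$ is the coordinate projection onto the lines not chosen, then $T_u-J$ has been replaced by $\Pi(T_u-J)-(I-\Pi)J$. The second term has norm at most $(4w^{8h}/q)^{1/2}=2w^{-h}\le1/w$, which gives (iii). \qed

\medskip

We now define four structures in turn. The first places a blowup of $F$ on each line, as is common in Erd\H os--Rogers constructions (see~\cite{DR}).

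\begin{itemize}
\item $B$ has vertex set $[q]$. For each line $y$ and each edge $(u_1,\ldots,u_r)$ of $F$, all tuples in $W_{u_1}(y)\times\cdots\times W_{u_r}(y)$ are edges of $B$. (For digraphs, $r=2$.)

\item $P$ is the $s$th tensor power of $B^{[\ell]}$. A vertex of $P$ consists of $s$ words from $[q]^\ell$, called its components. A tuple is an edge of $P$ if it is an edge of $B^{[\ell]}$ in every component.

\item A vertex of $\Omega$ has one component in $[q]^\ell$ for each $h$-subset $S$ of $[m]$. For $i\in[m]$, let $p_i:V(\Omega)\to V(P)$ be the projection onto the $s$ components with $i\in S$. A tuple $e$ is an edge of $\Omega$ if $p_i(e)$ is an edge of $P$ for some $i$.

\item Put $n=t^K$ and choose $z_1,\ldots,z_n\in V(\Omega)$ uniformly and independently. Then $D$ has vertex set $[n]$, and $(j_1,\ldots,j_r)$ is an edge of $D$ if $(z_{j_1},\ldots,z_{j_r})$ is an edge of $\Omega$.
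\end{itemize}

The small subgraphs of $D$ are controlled by the following observation.

\medskip

{\bf Fact.} Suppose that $\phi:V(G)\to V(G')$ maps each edge of $G$ either to an edge of $G'$ or to a single vertex. If $G'$ is $F$-iterated and each fibre of $\phi$ induces an $F$-iterated subgraph of $G$, then $G$ is $F$-iterated.

\medskip

Indeed, embed $G'$ in a lexicographic power of $F$, and embed all the fibres in one other such power. Send each vertex $v$ to the word of $\phi(v)$ followed by the word of $v$ in its fibre. This is an embedding of $G$. Since edgeless structures are $F$-iterated, the Fact applies in particular when $\phi$ is a homomorphism.

\medskip

{\bf Claim 2.} Every subgraph of $D$ with at most $h$ edges is $F$-iterated.

{\bf Proof of Claim.} We prove the statement for $B$, then for $B^{[\ell]}$, and then for $D$.

Let $G\subseteq B$ have between $1$ and $h$ edges, and use induction on their number. For each edge choose a line that produces it. By (ii), these lines and all the points span a forest in the incidence graph. Delete one of these lines, say $y$, from the forest. Each remaining tree contains at most one point of $W(y)$. Put $\phi(x)=u$ if the tree containing $x$ meets $W_u(y)$, and $\phi(x)=1$ if it misses $W(y)$. Then $\phi$ maps the edges produced by $y$ to edges of $F$, and maps every other edge of $G$ to a single vertex. Each fibre has fewer edges than $G$, so the Fact shows that $G$ is $F$-iterated.

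Next let $G\subseteq B^{[\ell]}$ have at most $h$ edges, and use induction on $\ell$. The first coordinate maps each edge of $G$ to an edge of $B$ or to a single vertex. The edges obtained form a subgraph of $B$ with at most $h$ edges, and the fibres are subgraphs of $B^{[\ell-1]}$. The Fact applies again.

Finally let $G\subseteq D$ have at most $h$ edges. Each of them is an edge because of some index $i\in[m]$. Let $S$ be an $h$-set containing one such index for every edge of $G$. Sending $j$ to the $S$-component of $z_j$ is a homomorphism from $G$ onto a subgraph of $B^{[\ell]}$ with at most $h$ edges. The Fact completes the proof. \qed

\medskip

It remains to find $F$ in every $t$-set. Write $\mu(X)$ for the density of a set $X$ in $V(P)$ or $V(\Omega)$. Disjoint sets $X_1,\ldots,X_f$ form a \emph{blowup} of $F$ if every tuple in $X_{u_1}\times\cdots\times X_{u_r}$ is an edge whenever $(u_1,\ldots,u_r)$ is an edge of $F$. Theorem~\ref{blowup} in the next section shows that every $X\subseteq V(P)$ with $\mu(X)\ge w^{-s}$ contains a blowup of $F$ whose parts have density at least $q^{-2s}$.

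\medskip

{\bf Claim 3.} There is a family $\mathcal Z$ of at most $f^{mq^{2s}}$ subsets of $V(\Omega)$, each of density at most $w^{-sm/h}$, such that every $F$-free set in $\Omega$ lies in a member of $\mathcal Z$.

{\bf Proof of Claim.} For each $X\subseteq V(P)$ with $\mu(X)\ge w^{-s}$, fix a blowup $X_1,\ldots,X_f$ as above. An $F$-free subset of $X$ misses some $X_u$, so it lies in one of the $f$ sets $X\setminus X_u$. Start from $X=V(P)$ and repeat this until the density falls below $w^{-s}$. There are at most $q^{2s}$ steps. We obtain a family $\mathcal X$ of at most $f^{q^{2s}}$ sets, each of density less than $w^{-s}$, such that every $F$-free set in $P$ lies in one of them.

If $U$ is $F$-free in $\Omega$, then $p_i(U)$ is $F$-free in $P$ for each $i$, because a copy of $F$ in $p_i(U)$ lifts to one in $U$. So $U$ lies in a set
$$Z=\bigcap_{i=1}^m p_i^{-1}(X^{(i)})\qquad\hbox{with } X^{(1)},\ldots,X^{(m)}\in\mathcal X.$$
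Let $\mathcal Z$ be the family of all these sets. Shearer's inequality~\cite{CGFS} states that if each coordinate of a finite product set is retained by exactly $h$ of the coordinate projections $p_1,\ldots,p_m$, then $|Z|^h\le\prod_i|p_i(Z)|$ for every subset $Z$. Hence $\mu(Z)^h\le\prod_i\mu(X^{(i)})\le w^{-sm}$. \qed

\medskip

Fix $Z\in\mathcal Z$. By (\ref{par}) we have $n\mu(Z)\le1$, so the probability that $z_j\in Z$ for at least $t$ indices $j$ is at most
$${n\choose t}\mu(Z)^t\le \frac1{t!}\le2^{-t}.$$
Also $m\log f\le2sf<q^s$, so $|\mathcal Z|<2^{q^{3s}}\le2^t$. We may therefore choose $z_1,\ldots,z_n$ so that no member of $\mathcal Z$ contains $z_j$ for $t$ indices $j$. If $U\subseteq[n]$ is $F$-free in $D$, then $\{z_j:j\in U\}$ is $F$-free in $\Omega$, and Claim 3 gives $|U|<t$. \qed

\section{Supersaturation}
We first recall why $F$-iterated structures cannot be avoided. The argument is the cloning argument of~\cite[Theorem 3.1]{MR}, and for $r$-graphs this consequence of it appears in~\cite{HN}. Given a vertex $v$ of $G$, let $G(v,F)$ be obtained by replacing $v$ with $f$ clones that span a copy of $F$.

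\begin{theorem}\label{super}
Let $G$ have $j$ vertices, let $v\in V(G)$, and let $M\ge\max\{t,j,r(G,F;t)\}$ be an integer. Then $r(G(v,F),F;t)\le M^{j+1}$.
\end{theorem}
\proof Take a structure on $N=M^{j+1}$ vertices in which every $t$-set contains $F$. Then every $M$-set contains $G$, so the number of embeddings of $G$ is at least
$${N\choose M}\Big/{N-j\choose M-j}\ge(N/M)^j=MN^{j-1}.$$
Hence some $M$ of these embeddings agree on $V(G)\setminus\{v\}$. Their images of $v$ are $M\ge t$ distinct vertices, which contain a copy of $F$. This gives a copy of $G(v,F)$. \qed

\medskip

Every $F^{[\ell]}$ is obtained from a single vertex by repeating this operation, so the first part of Theorem~\ref{general} follows.

For the lower bound we need blowups inside the tensor power $P$. Since $q^{-2s}=(w^{-s})^{20h}$, the next theorem finds them at a polynomial cost whose exponent does not depend on $s$. The proof restricts to a cell in which the next letters are well spread, a device known as blockwise density in communication complexity~\cite{GLMWZ}, and then uses the expansion of the lines.

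\begin{theorem}\label{blowup}
Let $P$, $q$, $s$ and $w$ be as in Section 2. Every $X\subseteq V(P)$ with $\mu(X)\ge w^{-s}$ contains sets $X_1,\ldots,X_f$ that form a blowup of $F$ and satisfy $\mu(X_u)\ge q^{-2s}$ for all $u$.
\end{theorem}
\proof A \emph{cell} is a subset $C$ of $V(P)$ obtained by prescribing a prefix, possibly empty, of each of the $s$ components. Let $d(C)$ be the total length of these prefixes, so that $\mu(C)=q^{-d(C)}$. Choose a cell $C$ that maximizes
$$w^{-d(C)}\,\frac{|X\cap C|}{|C|}.$$
Comparison with the cell $V(P)$ shows that the maximum is at least $w^{-s}$. Hence $d(C)\le s$ and
\begin{equation}\label{cell}\mu(X\cap C)\ge w^{-s}q^{-s}.\end{equation}
As $\ell=s+1$, each of the prefixes is followed by at least one more letter. For $x\in C$, let $\nu(x)\in[q]^s$ list these next letters.

Let $x$ be a uniformly random element of $X\cap C$. For $I\subseteq[s]$ and $b\in[q]^I$ put
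$$\rho_I(b)=q^{|I|}\,\mathbb P\big(\nu(x)_c=b_c\hbox{ for all }c\in I\big),$$
and write $\rho=\rho_{[s]}$. If $C'$ is the cell obtained from $C$ by appending the letters of $b$, then $\rho_I(b)$ is the ratio of $|X\cap C'|/|C'|$ to $|X\cap C|/|C|$. By the choice of $C$ we get $\rho_I(b)\le w^{|I|}$. Take $L^2$ norms with respect to uniform probability measures. Since $\rho_I$ is nonnegative with mean 1,
$$\|\rho_I\|_2\le w^{|I|/2}.$$

Fix $u\in[f]$ and write $T_u=J+E$, so that $\|E\|\le2/w$ by Claim 1(iii). Expand $T_u^{\otimes s}$ as a sum over $I\subseteq[s]$, where the term indexed by $I$ has the factor $E$ in the positions of $I$ and the factor $J$ elsewhere. As $J$ averages out a coordinate, this term sends $\rho$ to the function $E^{\otimes I}\rho_I$ of the coordinates in $I$. For $I=\emptyset$ this is the constant 1. Therefore
$$\big\|T_u^{\otimes s}\rho-1\big\|_2\le\sum_{I\ne\emptyset}\Big(\frac2w\Big)^{|I|}w^{|I|/2}=\Big(1+\frac2{\sqrt w}\Big)^s-1\le\frac{4s}{\sqrt w},$$
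where the last step uses $2s\le\sqrt w$. It follows that the proportion of $y\in[q]^s$ with $(T_u^{\otimes s}\rho)(y)<1/2$ is at most $64s^2/w$, which is less than $1/f$ by (\ref{par}). So there is one $y=(y_1,\ldots,y_s)$ such that $(T_u^{\otimes s}\rho)(y)\ge1/2$ for every $u\in[f]$.

For this $y$ define
$$X_u=\{x\in X\cap C:\ \nu(x)\in W_u(y_1)\times\cdots\times W_u(y_s)\}.$$
By the definition of $T_u$ we have $(T_u^{\otimes s}\rho)(y)=(q/w^3)^s\,|X_u|/|X\cap C|$. Together with (\ref{cell}) this gives
$$\mu(X_u)\ge\frac12\Big(\frac{w^3}q\Big)^sw^{-s}q^{-s}\ge q^{-2s}.$$
The sets $X_u$ are disjoint by Claim 1(i). Let $(u_1,\ldots,u_r)$ be an edge of $F$ and choose one vertex from each of $X_{u_1},\ldots,X_{u_r}$. In component $c$ these vertices share a prefix, and their next letters lie in $W_{u_1}(y_c),\ldots,W_{u_r}(y_c)$ and so form an edge of $B$. Thus they form an edge of $B^{[\ell]}$ in every component, and hence an edge of $P$. \qed

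\section{Growing balls}
In this section we prove the upper bound in Theorem~\ref{main}. The method is ball growing, as in Seymour's work on packing directed cycles~\cite{S}. For $g=3$ it recovers the Erd\H os--Hajnal bound.

\begin{theorem}\label{balls}
Let $g\ge3$, $k=\lfloor(g-1)/2\rfloor$, $n\ge2$ and $\theta=(2\log n)^{-1/(k+1)}$. Every digraph on $n$ vertices with no directed cycle of length at most $g$ has an acyclic set of size at least $n^\theta$.
\end{theorem}

The inequality $n^\theta\ge t$ is equivalent to $n\ge t^{(2\log t)^{1/k}}$, so this gives the bound we want.

\bigskip

{\bf Proof of Theorem \ref{balls}.} Note that $0<\theta<1$. Suppose the theorem fails, and let $V$ be a minimal set of vertices with no acyclic subset of size at least $|V|^\theta$. Put $N=|V|$, so that $2\le N\le n$. We work inside $V$ and write $\mu(A)=|A|/N$.

Let $A$ and $A'$ be disjoint proper subsets of $V$ with no edge from $A$ to $A'$. The union of an acyclic subset of $A$ and an acyclic subset of $A'$ is acyclic. By the minimality of $V$,
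\begin{equation}\label{oneway}\mu(A)^\theta+\mu(A')^\theta<1.\end{equation}
For a nonempty proper subset $A$, let $A^+$ consist of $A$ and its out-neighbors. Applying (\ref{oneway}) with $A'=V\setminus A^+$ gives
$$1-\mu(A^+)\le(1-\mu(A^+))^\theta<1-\mu(A)^\theta,$$
so $\mu(A^+)>\mu(A)^\theta$. The same holds for in-neighbors.

Fix $v\in V$. Let $R_j^+$ be the set of vertices that can be reached from $v$ by a directed path of length at most $j$, and let $R_j^-$ be the set of vertices from which $v$ can be reached in this way. By induction $\mu(R_j^\pm)\ge N^{-\theta^j}$ for all $j$. In particular $|R_k^-|\ge|R_1^-|\ge2$.

Now take $A=R_k^+$ and $A'=R_k^-\setminus\{v\}$, so that $|A'|\ge|R_k^-|/2$. A common vertex of $A$ and $A'$, or an edge from $A$ to $A'$, would give a directed cycle of length at most $2k+1\le g$. Both sets are nonempty, so (\ref{oneway}) applies and yields
$$1>(1+2^{-\theta})N^{-\theta^{k+1}}\ge\frac32\,n^{-\theta^{k+1}}=\frac3{2\sqrt2}.$$
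This is a contradiction. \qed

\section{Concluding remarks}

$\bullet$ Theorem~\ref{main} shows that, for each fixed $g$ and large $t$, $\log r_g(t)$ lies between $(\log t)^{1+c/g}$ and $(\log t)^{1+C/g}$, where $c$ and $C$ are absolute positive constants. We have not determined the exact exponent. For directed triangles it lies between $3/2$ and $2$.

\begin{problem}
Is $\log r_3(t)=(\log t)^{3/2+o(1)}$?
\end{problem}

$\bullet$ Theorems~\ref{construction} and~\ref{balls} allow $g$ to grow with $n$, and they nearly locate the point at which acyclic sets of polynomial size are forced. Fix $\epsilon>0$. If $g\ge\epsilon\log\log n$, then the exponent $\theta$ in Theorem~\ref{balls} is bounded below by a positive constant. Suppose instead that
$$g\le(1-\epsilon)\frac{\log\log n}{\log\log\log n}.$$
Fix $K$ and put $h=g$, $f=g+1$ and $t=\lceil n^{1/K}\rceil$. The logarithm of the right side of (\ref{large}) is at most $g\log g+O_K(g)$, so (\ref{large}) holds for large $n$. Hence there are $n$-vertex digraphs with no directed cycle of length at most $g$ whose acyclic sets all have size $n^{o(1)}$.

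\begin{problem}
Do such digraphs exist for every function $g=o(\log\log n)$?
\end{problem}

$\bullet$ Our digraphs are not tournaments, and the proof of Claim 2 gives no control over pairs of nonadjacent vertices. The construction therefore does not decide the Erd\H os--Hajnal conjecture. It does show that a proof of the tournament form of that conjecture must use the fact that every pair of vertices is joined.

\end{document}
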